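\documentclass[10pt]{amsart}

\usepackage{amssymb, amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\numberwithin{equation}{section}

\newcommand\FF{\mathbb F}
\newcommand\ZZ{\mathbb Z}
\newcommand\cO{\mathcal O}
\newcommand\cL{\mathcal L}
\newcommand\cN{\mathcal N}
\newcommand\fB{\mathfrak B}
\newcommand\fm{\mathfrak m}
\DeclareMathOperator\Tr{Tr}
\DeclareMathOperator\Spec{Spec}
\def\bs{^{\bigstar}}

\begin{document}

\title{Tight closure is not computable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

We study ideals in commutative algebras of finite type over the prime field
$\FF_p$, so that rings, ideals and elements are given by finitely many data.
The {\it tight closure} $I^*$ of an ideal, due to M.~Hochster and C.~Huneke
\cite{HH1}, is defined by an infinite sequence of conditions
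$cf^q\in I^{[q]}$. Each of these can be tested with Gr\"obner bases, and it is
a long--standing question whether some finite procedure decides if
$f\in I^*$. The same question arises for the {\it Frobenius closure} $I^F$.
The hope for such procedures is one motivation for the test exponents of
\cite{HH3} and \cite{KS}, see \cite{Br2} and the recent survey \cite{MaMi}.

\medskip

The known positive results concern special classes of ideals. Tight closure is
computable wherever it agrees with plus closure. This holds for parameter
ideals in domains by K.~E.~Smith \cite{Sm}, and for homogeneous ideals of
finite colength in two--dimensional standard graded domains over a finite field
by H.~Brenner \cite{Br1}. For the Frobenius closure of parameter ideals there
are finite tests in several classes of rings, see \cite{KS, HKSY, Qu}. In the
other direction, there need not be one Frobenius test exponent for all ideals
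\cite{Br2}, and tight closure need not commute with localization or agree with
plus closure \cite{BM}. These examples rule out particular methods, but leave
open the existence of an algorithm.

\medskip

We show that there is none. {\it For every prime $p$ there is a normal standard
graded domain of dimension four over $\FF_p$ in which membership in tight
closure is undecidable}, even for homogeneous ideals of finite colength
(Theorem \ref{main}). It follows that equality of Hilbert--Kunz multiplicities
is undecidable, and that tight closure is not computable in a certain
hypersurface. Membership in Frobenius closure is undecidable as well
(Theorem \ref{frob}). So is membership in the tight closure of an ideal
generated by a system of parameters, once the ring may have components of
different dimensions (Theorem \ref{sop}).

\medskip

Theorems \ref{frob} and \ref{sop} use the idea behind A.~K.~Singh's NE closure \cite{Si}: a
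component of small dimension imposes conditions of its own so long as the
multiplier $c$ may not vanish on it, and these are lost once it may. We encode
a machine by linear conditions along subvarieties. For Frobenius closure and
for parameter ideals, we read off its behavior on small components attached as
in \cite[Example 5.5]{Si} and \cite[Theorem 3.2]{Si} respectively. In a domain
the multiplier may vanish on any proper subvariety, and there
we impose the conditions to an order which grows with the degree, so
that no fixed $c$ can erase them.

\medskip

Several other ingredients have precedents. Counter machines were encoded in
ideal membership problems by Mayr and Meyer \cite{MM}, and storing two counters
in one integer is a device of Minsky \cite{Mi}. The passage from Frobenius
pull--backs of cohomology classes to modules and ideals follows the approach of
Brenner \cite{Br2, Br3}. An analogous undecidability theorem for
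$\ell^2$--cohomology is due to Grabowski \cite{Gr}.

\section{Notation and terminology}

A prime $p$ is fixed, and $q=p^e$ ranges over its powers. The ideal $I^{[q]}$
is generated by the $q$th powers of the elements of $I$. We write $f\in I^F$ if
$f^q\in I^{[q]}$ for some $q$, and $f\in I^*$ if there is an element $c$,
outside every minimal prime, with $cf^q\in I^{[q]}$ for all $q\gg0$.

A {\it graded ring} is a finitely generated $\mathbb N$--graded algebra $R$
with $R_0=\FF_p$, and $\fm$ is its homogeneous maximal ideal. A {\it system of
parameters} is a list of $\dim R$ elements generating an $\fm$--primary ideal.
The {\it NE closure} $I\bs$ of \cite{Si} is defined like $I^*$, except that $c$
need only avoid the minimal primes $P$ with $\dim R/P=\dim R$.

For a graded $R$--module $M$, let $F^e(M)$ be its base change along the $e$th
power of Frobenius, and let $\xi^q$ be the image in it of $\xi\in M$. We grade
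$F^e(M)$ so that $\deg c\xi^q=\deg c+q\deg\xi$. When $R$ is a domain,
$\xi\in0^*_M$ means that some $c\ne0$ satisfies $c\xi^q=0$ for all $q\gg0$. For
homogeneous $\xi$ we may take $c$ homogeneous.

\medskip

A {\it machine} has two counters with values in $\mathbb N$ and finitely many
states, among them an initial state $\sigma_1$ and a final state
$\sigma_\infty$. Each state other than $\sigma_\infty$ carries one instruction,
of one of two kinds:
\begin{itemize}
\item add $1$ to counter $i$ and go to $\sigma'$;
\item if counter $i$ is positive, subtract $1$ from it and go to $\sigma'$;
otherwise go to $\sigma''$.
\end{itemize}
The machine {\it halts} if it reaches $\sigma_\infty$ when started in
$\sigma_1$ with both counters zero.

\medskip

The facts we quote from the literature are collected here.

\begin{thm}\label{known}
Let $R$ be a graded ring.

$(1)$ If $R$ is a domain, it has a test element: an element $c\ne0$ such that,
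for all $I$ and $f$, we have $f\in I^*$ if and only if $cf^q\in I^{[q]}$ for
every $q$.

$(2)$ We have $f\in I^*$ if and only if $\overline f\in(IR/P)^*$ for every
minimal prime $P$. We have $f\in I\bs$ if and only if this holds for every
minimal prime $P$ with $\dim R/P=\dim R$.

$(3)$ If $R$ is a domain and $I$ is generated by a system of parameters, then
$f\in I^*$ if and only if $f\in IR'$ for some module--finite extension
$R\subseteq R'$.

$(4)$ If $R$ is a normal domain and $I\subseteq J$ are $\fm$--primary, then
$J\subseteq I^*$ if and only if the Hilbert--Kunz multiplicities $e_{HK}(I)$
and $e_{HK}(J)$ are equal.

$(5)$ Let $X$ be a normal projective variety of dimension $n$ over $\FF_p$ with
function field $K$, and $\omega_X$ the sheaf of rational $n$--forms regular in
codimension one. For a line bundle $\cL$, the space $H^n(X,\cL^{-1})$ is
naturally dual to $H^0(X,\omega_X\otimes\cL)$. If $\cL\subseteq K$, the dual of
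$F^e:H^n(X,\cL^{-1})\to H^n(X,\cL^{-q})$ is given on rational forms by the
iterated Cartier operator $\Tr^e$. This operator is additive and satisfies
$\Tr^e(g^q\omega)=g\Tr^e(\omega)$. If $u_1,\dots,u_n$ is a separating
transcendence basis of $K$ and $\Lambda=\bigwedge du_i/u_i$, then
$\Tr^e(u^a\Lambda)$ is $u^{a/q}\Lambda$ for $a\in q\ZZ^n$, and is $0$ for all
other $a\in\ZZ^n$.

$(6)$ No algorithm decides whether a given machine halts. More precisely, the
set of machines which halt is $\Sigma^0_1$--complete.
\end{thm}

\begin{proof}
For (1) see \cite[Theorem 6.1]{HH2}, and for (2) see
\cite[Proposition 6.25]{HH1} and \cite[Proposition 4.4]{Si}. Part (3) is the
main theorem of \cite{Sm}, and (4) is \cite[Theorem 8.17]{HH1} applied to
$R_\fm$. For (5) see \cite[III.7]{Ha} and \cite[\S1.3]{BK}, and for (6) see
\cite[Chapter 14]{Mi}.
\end{proof}

\section{Main results}

We first turn a machine into a system of linear equations whose unknowns lie in
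prescribed subrings of
$$
A=\FF_p[x_1^{\pm1},x_2^{\pm1},y^{\pm1}].
$$
Let $L$ be the fraction field of $A$. Fix primes $p<\ell_1<\ell_2=\ell$, and a
power $C$ of $p$ with $C>p(\ell+2)^2$. Let $\Phi$ be the set of maps
$\varphi(n)=\alpha n+\beta$ on $\ZZ$ with $\alpha\in\{1,\ell_1,\ell_2\}$ and
$0\le\beta<\ell$.

Given a machine, adjoin a new state $\sigma_0$. A {\it configuration} is a pair
$(\sigma,m)$ of a state and an integer. A {\it rule}
$\rho=(\sigma,\varphi,\sigma',\varphi')$, with $\varphi,\varphi'\in\Phi$,
provides for each $n\in\ZZ$ an edge $(\rho,n)$ from $(\sigma,\varphi(n))$ to
$(\sigma',\varphi'(n))$. We take the rule $\rho_0$ given by
$(\sigma_0,n)\to(\sigma_1,n+1)$. For an instruction of the first kind at
$\sigma$ we take the rule $(\sigma,n)\to(\sigma',\ell_in)$, and for one of the
second kind the rules
$$
(\sigma,\ell_in)\to(\sigma',n),\qquad
(\sigma,\ell_in+\beta)\to(\sigma'',\ell_in+\beta)\quad(0<\beta<\ell_i).
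$$
Exactly one edge leaves $(\sigma,m)$ if $\sigma\ne\sigma_\infty$, and none if
$\sigma=\sigma_\infty$. Reading $\ell_1^a\ell_2^b$ as the pair of counters
$(a,b)$, we see that the machine halts if and only if the path from
$(\sigma_0,0)$ reaches the state $\sigma_\infty$.

\medskip

Consider the subrings of $A$ spanned by the monomials $x_1^{a_1}x_2^{a_2}y^b$
in the following cones:
\begin{align*}
B_{\rm in}&:\quad |a_1|\le b,\ |a_2|\le b,\\
B_{\rm ax}&:\quad |a_2|\le b,\\
B_\varphi&:\quad |a_1-\alpha a_2-\beta Cb|\le b,
   \qquad\text{for }\varphi(n)=\alpha n+\beta\text{ in }\Phi.
\end{align*}
Let $\fB$ be the finite set consisting of these rings and the two rings
$$
W_i=\FF_p[x_1^{\pm1},x_2^{\pm1},\,y(x_i-1)^{C-1}],\qquad i=1,2.
$$
It does not depend on the machine. Each $B\in\fB$ is finitely generated and
normal, has fraction field $L$, and lies in $\FF_p[x_1^{\pm1},x_2^{\pm1},y]$.
Set
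$$
J(B)=\{s\in B:\text{ for every }h\in A\text{ we have }hs^n\in B
\text{ for }n\gg0\}.
$$
This is an ideal of $B$, namely the intersection of the radicals of the ideals
$B:_Bh$. When $B$ is defined by a cone, $J(B)$ contains the monomials in the
interior of the cone. The ideal $J(W_i)$ contains $y(x_i-1)^C=y(x_i^C-1)$.

\medskip

The system $\Sigma$ attached to the machine has an unknown
$s_0\in B_{\rm in}$, and for each rule $\rho=(\sigma,\varphi,\sigma',\varphi')$
it has unknowns
$$
s_{\rho,1}\in B_{\rm ax},\qquad s_{\rho,2}\in B_\varphi,\qquad
s_{\rho,3}\in B_{\varphi'},\qquad s_{\rho,4}\in B_{\rm ax}.
$$
We require that
\begin{equation}\label{move}
s_{\rho,1}-s_{\rho,2}\in W_2,\qquad s_{\rho,2}-s_{\rho,3}\in W_1,\qquad
s_{\rho,3}-s_{\rho,4}\in W_2,
\end{equation}
and that for each state $\sigma\ne\sigma_\infty$,
\begin{equation}\label{flow}
\sum_{\rho\text{ leaving }\sigma}s_{\rho,1}
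-\sum_{\rho\text{ entering }\sigma}s_{\rho,4}
=\begin{cases}s_0&\text{if }\sigma=\sigma_0,\\0&\text{otherwise.}\end{cases}
\end{equation}
We regard the differences in \eqref{move} as further unknowns. Then $\Sigma$ is
a finite system of homogeneous linear equations, with coefficients in $\FF_p$,
in unknowns $s_\nu\in B_\nu$, where each $B_\nu$ belongs to $\fB$.

\begin{lem}\label{complete}
If the machine halts, then $\Sigma$ has a solution with $s_0=y$ and
$s_\nu\in J(B_\nu)$ for all $\nu$.
\end{lem}

\begin{proof}
Define $s_{\rho,1},\dots,s_{\rho,4}$ as the sums, over the edges $(\rho,n)$ of
the path from $(\sigma_0,0)$, of the respective monomials
$$
yx_1^{C\varphi(n)},\qquad yx_1^{C\varphi(n)}x_2^{Cn},\qquad
yx_1^{C\varphi'(n)}x_2^{Cn},\qquad yx_1^{C\varphi'(n)}.
$$
Each of these, like $s_0=y$, is interior to the relevant cone. The consecutive
differences are multiples of $y(x_2^C-1)$, $y(x_1^C-1)$ and $y(x_2^C-1)$ by
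Laurent polynomials in $x_1,x_2$. Finally \eqref{flow} holds because each edge
of the path begins where the previous one ends.
\end{proof}

\begin{lem}\label{sound}
If $\Sigma$ has a solution with $s_0\notin\FF_p$, then the machine halts.
\end{lem}

\begin{proof}
Some monomial $x_1^{a_1}x_2^{a_2}y^b$ with $b\ge1$ and $|a_1|,|a_2|\le b$
occurs in $s_0$. Let $Q$ be the power of $p$ with $Q\le(C-1)b<pQ$, so that
$Q>(\ell+2)^2b$. For $s\in A$ and integers $m,n$, let $s[m,n]$ be the
coefficient of $x_1^{a_1+Qm}x_2^{a_2+Qn}y^b$ in $s$. We make three observations.

(a) Since $Q>2b$, we have $s_0[m,n]\ne0$ exactly when $m=n=0$. Likewise
$s[m,n]=0$ for $s\in B_{\rm ax}$ and $n\ne0$.

(b) The coefficient of $y^b$ in an element $w\in W_i$ is divisible by
$(x_i-1)^{(C-1)b}$, and so by $x_i^Q-1$. Hence $\sum_m w[m,n]=0$ for each $n$
if $i=1$, and $\sum_n w[m,n]=0$ for each $m$ if $i=2$.

(c) If $s\in B_\varphi$ with $\varphi(n)=\alpha n+\beta$, and $s[m,n]\ne0$, then
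$$
|Q(m-\alpha n)-\beta Cb|\le b+|a_1|+\alpha|a_2|\le(\ell+2)b.
$$

By \eqref{flow} we have $s_{\rho_0,1}=s_0$, and so (a) and (b) give
$\sum_{m,n}s_{\rho_0,3}[m,n]=s_0[0,0]\ne0$. Applying (c) with
$\alpha=\beta=1$, we find an integer $j$ with $|Qj-Cb|\le(\ell+2)b$. Then
$$
0<Qj\le(C-1)b+(\ell+3)b<(p+1)Q.
$$
Thus $1\le j\le p$, and $j$ is prime to $\ell_1\ell_2$. In the situation of (c)
we now have $|Q(m-\alpha n-\beta j)|\le(1+\beta)(\ell+2)b<Q$, that is,
\begin{equation}\label{line}
m=\alpha n+\beta j.
\end{equation}
In this equation $j$ divides $m$ if and only if it divides $n$.

Give the edge $(\rho,n)$ the weight
$$
g(\rho,n)=s_{\rho,2}[j\varphi(n),jn]=s_{\rho,3}[j\varphi'(n),jn].
$$
The two expressions agree by \eqref{line}, (b), and the middle condition of
\eqref{move}. Only finitely many weights are nonzero. In the same way, using
(a), the outer conditions of \eqref{move} give
$$
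s_{\rho,1}[jm,0]=\sum_{\varphi(n)=m}g(\rho,n),\qquad
s_{\rho,4}[jm,0]=\sum_{\varphi'(n)=m}g(\rho,n).
$$
Consider a configuration $(\sigma,m)$ with $\sigma\ne\sigma_\infty$. By
\eqref{flow}, the weight leaving it minus the weight entering it is zero,
except at $(\sigma_0,0)$, where this difference is $s_0[0,0]\ne0$.

Let $U$ be the set of configurations from which $\sigma_\infty$ is never
reached. As at most one edge leaves any configuration, each edge has both or
neither of its ends in $U$. The sum of the differences over $U$ is therefore
zero, and consequently $(\sigma_0,0)\notin U$.
\end{proof}

We now construct the ring $R$. For each $B\in\fB$ choose a finite set $V_B$ of
nonzero algebra generators with $1\in V_B$, and arrange that
$y\in V_{B_{\rm in}}$. These sets define a morphism from $\Spec A$ to
$\prod_B\mathbb P^{|V_B|-1}$. The closure $X_0$ of its image is a projective
variety with function field $L$, on which
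$$
\cL_B=\sum_{g\in V_B}g\,\cO_{X_0}\subseteq L
$$
is invertible. Each $\cL_B$ contains $\cO_{X_0}$, and so is contained in the
product $\cL=\prod_B\cL_B$. Note that
\begin{equation}\label{inB}
H^0(X_0,\cL_B^q)\subseteq B.
\end{equation}
Indeed, the normal ring $B$ is the intersection of the valuation rings of $L$
which contain it. Each of these contains a local ring of $X_0$, and hence also
the stalk of $\cL_B^q$ there.

Let $K=L(t)$, where
$$
t^{p+1}=1-y^{-1}.
$$
Then $K=\FF_p(x_1,x_2,t)$ is separable over $L$. Let $\pi:X\to X_0$ be the
normalization of $X_0$ in $K$. We use the same symbol for a line bundle on
$X_0$ and its pull--back. Fix a very ample $\cO_{X_0}(1)$, replacing it by a
power so that
$$
R=\bigoplus_{j\ge0}H^0(X,\cO_X(j))
$$
is generated in degree one. This is a normal standard graded domain of
dimension four over $\FF_p$, independent of the machine.

\begin{lem}\label{modules}
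Let $\cN$ range over a finite set of line bundles on $X$. There exist
$\delta>0$, finitely generated $\mathbb N$--graded $R$--modules $M(\cN)$
functorial in $\cN$, and natural maps
$$
\theta_q:F^e(M(\cN))_{q\delta+k}\longrightarrow H^3(X,\cN^q(k)),\qquad k\ge0,
$$
which are bijective for $q=1$ and for all $q\gg0$. They satisfy
$\theta_q(c\xi^q)=c\,F^e(\theta_1(\xi))$ for $\xi\in M(\cN)_\delta$ and
$c\in R_k$.
\end{lem}

\begin{proof}
Let $\Gamma=\bigoplus_{j\ge0}H^0(X,\cN(j))$, and let $P_\bullet$ be a
resolution of $\Gamma$ by finitely generated graded free modules. Choose $d$
such that, for every $\cN$ in the set, $P_0,\dots,P_4$ are generated in degrees
less than $d$, and $\cN(j)$ has no higher cohomology for $j\ge d$. We may also
assume that $R$ has a system of parameters $z_0,\dots,z_3$ of degree $d$. Set
$\delta=4d$ and $M(\cN)=\Gamma/(z_0,\dots,z_3)\Gamma$.

The sheafification of $P_\bullet\to\Gamma\to0$ is an exact complex of vector
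bundles. It is locally split, and so stays exact under Frobenius pull--back.
After pulling back and twisting by $j\ge qd$, the terms $P_0,\dots,P_4$ become
sums of sheaves $\cO_X(i)$ with $i\ge q$. For $q\gg0$ these have no higher
cohomology. Since $\dim X=3$, the same is then true of $\cN^q(j)$ and of the
first two syzygy sheaves. Hence, for $q\gg0$ and all $j\ge qd$, the sheaf
$\cN^q(j)$ is acyclic and the natural map
$F^e(\Gamma)_j\to H^0(X,\cN^q(j))$ is bijective. Both statements also hold for
$q=1$.

For these $q$, the Koszul complex on $z_0^q,\dots,z_3^q$ gives an acyclic
resolution
\begin{multline*}
0\to\cN^q(k)\to\cN^q(k+qd)^{\oplus4}\to\cN^q(k+2qd)^{\oplus6}\\
\to\cN^q(k+3qd)^{\oplus4}\to\cN^q(k+4qd)\to0.
\end{multline*}
Thus sending $u$ to the \v Cech class of $u/(z_0z_1z_2z_3)^q$ induces the
required bijection $\theta_q$. Naturality and the last formula are clear from
this description.
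\end{proof}

Apply the lemma to $\cL^{-1}$ and the bundles $\cL_B^{-1}$, and write $\cL_\nu$
for $\cL_{B_\nu}$. Suppose $\Sigma$ has $r$ equations. The transpose of its
matrix, together with the inclusions $\cL^{-1}\subseteq\cL_\nu^{-1}$, defines a
map whose cokernel we call $M_\Sigma$:
$$
M(\cL^{-1})^{\oplus r}\longrightarrow\bigoplus_\nu M(\cL_\nu^{-1})
\longrightarrow M_\Sigma\longrightarrow0.
$$
Let $\Xi\subseteq M_\Sigma$ be the image of $M(\cL_0^{-1})_\delta$, the degree
$\delta$ part of the summand belonging to $s_0$.

\begin{prop}\label{key}
The space $\Xi$ lies in $0^*_{M_\Sigma}$ if and only if the machine does not
halt.
\end{prop}

\begin{proof}
The functor $F^e$ is right exact and fixes the coefficients of $\Sigma$. By
Lemma \ref{modules} and Theorem \ref{known} (5), for $q\gg0$ the dual of
$F^e(M_\Sigma)_{q\delta+k}$ is the space $D(q,k)$ of solutions $(\omega_\nu)$
of the equations of $\Sigma$ with
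$$
\omega_\nu\in H^0(X,\omega_X\otimes\cL_\nu^q(-k)).
$$
For $\xi\in M(\cL_0^{-1})_\delta$ and $c\in R_k$, the value of such a solution
on $c\xi^q$ is the pairing of $\theta_1(\xi)$ with $\Tr^e(c\omega_0)$. Since
$\theta_1$ is onto,
\begin{equation}\label{dual}
c\xi^q=0\text{ for all }\xi\in\Xi\iff
\Tr^e(c\omega_0)=0\text{ for all }(\omega_\nu)\in D(q,k).
\end{equation}

Suppose the machine does not halt. The sheaf $\pi_*\omega_X$ is torsion free,
so we may fix $k>0$ such that $\pi_*\omega_X(-k)$ embeds in a direct sum of
copies of $\cO_{X_0}(-1)$. Assume some element of $D(q,k)$ has
$\omega_0\ne0$. Projecting to a suitable summand gives a solution in the spaces
$H^0(X_0,\cL_\nu^q(-1))$ whose $0$th entry is nonzero. Multiply it by two
linearly independent sections of $\cO_{X_0}(1)$. By \eqref{inB} we obtain two
solutions of $\Sigma$ whose entries $s_0$ are linearly independent, contrary to
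Lemma \ref{sound}. Hence $\omega_0$ is always zero, and by \eqref{dual} any
nonzero $c\in R_k$ shows that $\Xi\subseteq0^*_{M_\Sigma}$.

\medskip

Now suppose the machine halts, and let $(s_\nu)$ be the solution from
Lemma \ref{complete}. Let $c\in R_k$ be any nonzero form, with divisor $Z$ on
$X$. As $\Xi$ is finite, it is enough to show that the conditions in
\eqref{dual} fail for infinitely many $q$.

Choose $q_0>1$, a power of $p^2$, such that each $s_\nu$ is a polynomial of
degree less than $q_0$ in the elements of $V_{B_\nu}$. Then $s_\nu$ is a global
section of $\cL_\nu^{q_0}$. Say that a prime divisor of $X$, with valuation
$v$, is {\it at infinity} if $v(h)<0$ for some $h\in A$. We claim that the
section $s_\nu$ vanishes along every such divisor. Its order there is
$v(s_\nu)-q_0\lambda$, where $\lambda=\min v(V_{B_\nu})\le0$. If $\lambda<0$,
this is positive since $v(s_\nu)\ge(q_0-1)\lambda$. If $\lambda=0$, then $v$ is
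nonnegative on $B_\nu$, and the relation $hs_\nu^n\in B_\nu$ forces
$v(s_\nu)>0$.

Set
$$
\Lambda=\frac{dx_1}{x_1}\wedge\frac{dx_2}{x_2}\wedge\frac{dy}y,\qquad
\Omega=t^{-1}\Lambda.
$$
The valuation of a prime divisor not at infinity is nonnegative on $A$. It is
positive on some nonzero element of $A$, because $K$ is algebraic over $L$. We
can therefore choose a nonzero $c'\in A$ such that
$\operatorname{div}(c'\Omega)-Z$ has negative coefficients only at infinity.
After multiplying by a monomial, which is a unit of $A$, we may assume that
$c'\in\FF_p[x_1^{\pm1},x_2^{\pm1},y^{-1}]$ and that the monomial $1$ occurs in
$c'$.

Let $b$ be a large power of $p^2$, and let $q=q_0b$. By the claim, the forms
$c's_\nu^b\Omega$ are global sections of $\omega_X(-Z)\otimes\cL_\nu^q$. They
satisfy the equations of $\Sigma$, since taking $b$th powers is
$\FF_p$--linear. Dividing by $c$, we get an element of $D(q,k)$ with
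$c\omega_0=c'y^b\Omega$. Now $t^{-1}=t^{-q}(1-y^{-1})^{(q-1)/(p+1)}$ and
$q-1=(b-1)+b(q_0-1)$. Hence $\Tr^e(c\omega_0)=t^{-1}\Tr^e(G\Lambda)$, where
$$
G=y^b\cdot\Big[c'\,(1-y^{-1})^{(b-1)/(p+1)}\Big]\cdot
(1-y^{-b})^{(q_0-1)/(p+1)}\in A.
$$
For $b\gg0$ the bracket is a polynomial in $y^{-1}$ of degree less than $b$.
The coefficient of the monomial $1$ in $G$ is therefore its coefficient in
$c'$, multiplied by $-(q_0-1)/(p+1)$. This integer is $1$ modulo $p$. By
Theorem \ref{known} (5) we conclude that $\Tr^e(c\omega_0)\ne0$.
\end{proof}

The next lemma passes from modules to ideals without changing the ring.

\begin{lem}\label{ideal}
From a presentation of a finitely generated $\mathbb N$--graded $R$--module $M$
and an element $\xi\in M_\delta$, one can compute a homogeneous $\fm$--primary
ideal $I$ and a form $f$ such that $f\in I^*$ if and only if $\xi\in0^*_M$.
\end{lem}

\begin{proof}
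Fix a nonzero linear form $z$, a minimal prime $\mathfrak p$ of $zR$, and a
linear form $w\notin\mathfrak p$. Let $v$ be the valuation of $R_{\mathfrak p}$
and $\mu$ the multiplicity of $R$. For a nonzero form $a$ of positive degree
the ring $R/aR$ has multiplicity $\mu\deg a$. Hence $v(a)\le\mu\deg a$ for all
nonzero forms $a$.

Write $M=P/N$, where $P$ is free on generators $\epsilon_1,\dots,\epsilon_n$ of
degrees $d_i\ge0$, and lift $\xi$ to $P$. Put $D=\mu\delta+1$, and define a map
$\psi:P\to R$ of degree $nD$ by
$$
\psi(\epsilon_i)=z^{iD}w^{(n-i)D+d_i}.
$$
Take $f=\psi(\xi)$ and $I=\psi(N)+\fm^{\delta+nD+1}$.

Let $c\in R_k$ and $q>\mu k$. The nonzero coordinates $a_i$ of an element of
$F^e(P)_{q\delta+k}$ satisfy $0\le v(a_i)\le\mu(q\delta+k)<qD$. The terms
$a_i\psi(\epsilon_i)^q$ thus have distinct values under $v$, and so $F^e(\psi)$
is injective in degree $q\delta+k$. Also, the $q$th Frobenius power of
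$\fm^{\delta+nD+1}$ is zero in degree $q(\delta+nD)+k$. It follows that
$cf^q\in I^{[q]}$ if and only if $c\xi^q=0$ in $F^e(M)$.
\end{proof}

\begin{thm}\label{main}
For every prime $p$ there is a normal standard graded domain $R$ of dimension
four over $\FF_p$ with the following property. From a machine one can compute a
homogeneous $\fm$--primary ideal $I$ and a form $f$ such that $f\in I^*$ if and
only if the machine does not halt. In particular, no algorithm decides
membership in tight closure in $R$, and none computes generators of $I^*$ from
generators of $I$.
\end{thm}

\begin{proof}
Fix presentations of the modules $M(\cL^{-1})$ and $M(\cL_B^{-1})$, matrices
for the maps $M(\cL^{-1})\to M(\cL_B^{-1})$, and a basis $\xi_1,\dots,\xi_g$ of
$M(\cL_0^{-1})_\delta$. These are finitely many data, independent of the
machine. From them and $\Sigma$ one writes down a block presentation of
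$M_\Sigma^{\oplus g}$. By Proposition \ref{key}, the element
$(\xi_1,\dots,\xi_g)$ of this module is in the tight closure of zero precisely
when the machine does not halt. Now apply Lemma \ref{ideal} and
Theorem \ref{known} (6).
\end{proof}

\begin{thm}\label{conseq}
$(1)$ No algorithm decides whether $e_{HK}(I)=e_{HK}(J)$, for homogeneous
$\fm$--primary ideals $I\subseteq J$ of $R$.

$(2)$ There is an irreducible polynomial $H$ such that membership in tight
closure is undecidable in $\FF_p[X_0,\dots,X_4]/(H)$.
\end{thm}

\begin{proof}
(1) Take $J=I+(f)$ and use Theorem \ref{known} (4).

(2) Let $u_0,\dots,u_3\in R$ be a separating transcendence basis of its
fraction field, and $z_0,\dots,z_3$ a homogeneous system of parameters. For
large $q$ the elements $w_i=u_i+z_i^q$ have leading forms $z_i^q$, so $R$ is
module--finite over $\FF_p[w_0,\dots,w_3]$. The extension of fraction fields is
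separable because $dw_i=du_i$, and so it has a primitive element $w_4\in R$.
Then $R'=\FF_p[w_0,\dots,w_4]$ is a hypersurface, and $aR\subseteq R'$ for some
nonzero $a\in R'$.

We claim that $f\in(f_1,\dots,f_n)^*$ in $R$ if and only if
$af\in(af_1,\dots,af_n)^*$ in $R'$. For one implication multiply the relations
$cf^q=\sum r_if_i^q$ by $a^{q+1}$, and for the other divide by $a^q$.
\end{proof}

\begin{rem}
By Theorem \ref{known} (1), the statement $f\notin I^*$ always has a finite
certificate. Thus the set of pairs $(f,I)$ with $f\in I^*$ in $R$ is
$\Pi^0_1$--complete. In particular it is not recursively enumerable, so no
effectively checkable kind of certificate accounts for all memberships in tight
closure. Our construction does not address rings of dimension three.
\end{rem}

\section{Frobenius closure}

Here there is no multiplier, and we can force $s_0$ to be nonconstant by
attaching two small components. Let $\tau$ be an indeterminate, and let $T$ be
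the subalgebra of $\FF_p[x_1^{\pm1},x_2^{\pm1},y][\tau]$ generated by the
products $\tau\prod_{B\in\fB}g_B$ with $g_B\in V_B$. Graded by the degree in
$\tau$, it is a domain of dimension four which contains $\tau$ and $\tau y$.
Let $H_B$ be the finite set of products $\prod_{B'\ne B}g_{B'}$ with
$g_{B'}\in V_{B'}$, and note that $1\in H_B$.

\begin{lem}\label{sandwich}
Let $s\in L$ and $B\in\fB$. If for some $q$ we have $(\tau h)^qs\in T$ for all
$h\in H_B$, then $s\in B$. Conversely, if $s\in B$, this condition holds for
all $q\gg0$.
\end{lem}

\begin{proof}
The space $\tau^{-q}T_q$ is spanned by the products having $q$ factors from
each $V_{B'}$. This proves the converse, since $1\in V_B$. For the first
statement, let $v$ be a valuation of $L$ which is nonnegative on $B$, so that
$\min v(V_B)=0$. Choose $h\in H_B$ with $v(h)$ least. Every element of
$\tau^{-q}T_q$ has value at least $qv(h)$, and so $v(s)\ge0$. As $B$ is normal,
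we get $s\in B$.
\end{proof}

Let $\mathfrak a$ be the kernel of the map $T\to\FF_p[\tau]\times\FF_p[\tau]$
which evaluates $(x_1,x_2,y)$ at $(1,1,0)$ and at $(1,1,1)$, and set
$$
T'=T[Y]/(\mathfrak aY).
$$
This ring is reduced, and its spectrum is $\Spec T$ with two planes attached.
What we need is that the annihilator of $Y^q$ in $T$ is $\mathfrak a$ for every
$q$.

\begin{thm}\label{frob}
From a machine one can compute an ideal $I$ and an element $f$ of the reduced
six--dimensional ring $T'[U_1,U_2]$ such that $f\in I^F$ if and only if the
machine halts. Hence membership in Frobenius closure is undecidable in this
ring.
\end{thm}

\begin{proof}
Consider the following linear system $E_q$ over $T'$, in unknowns $u_\nu$ and
$u_{\nu,h}$ for $h\in H_{B_\nu}$. It consists of the equations of $\Sigma$ in
the $u_\nu$, together with
$$
(\tau h)^qu_\nu-\tau^qu_{\nu,h}=0,\qquad Y^qu_0=(Y\tau y)^q.
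$$
The ring $T'$ is bigraded by the degrees in $\tau$ and $Y$, so if $E_q$ has a
solution, it has one with all entries in $T_q$. Write $u_\nu=\tau^qs_\nu$. By
Lemma \ref{sandwich} the $s_\nu$ form a solution of $\Sigma$. The last equation
says that $s_0(1,1,0)=0$ and $s_0(1,1,1)=1$, and so the machine halts by
Lemma \ref{sound}. Conversely, if the machine halts, Lemmas \ref{complete}
and \ref{sandwich} give a solution of $E_q$ for $q\gg0$.

The matrix and the right hand side of $E_q$ are obtained from those of $E_1$ by
raising the entries to the $q$th power. To a column $(a_0,\dots,a_n)$ associate
the form $\sum a_iU_1^iU_2^{n-i}$. Let $I$ be generated by the forms associated
to the columns of the matrix of $E_1$, and let $f$ be the form associated to
its right hand side. Comparing terms of degree $qn$ in $U_1,U_2$, we see that
$f^q\in I^{[q]}$ if and only if $E_q$ has a solution.
\end{proof}

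In particular, in this ring the least $q$ with $(I^F)^{[q]}=I^{[q]}$ is not
bounded by any computable function of the generators of $I$.

\section{Parameter ideals}

For ideals generated by systems of parameters, the components of small
dimension are the only obstacle to an algorithm. The positive statement is a
formal consequence of the results of Smith and Singh.

\begin{prop}\label{NE}
In any graded ring $S$, membership in the NE closure of an ideal generated by a
system of parameters is decidable. If $S$ is equidimensional, the same is true
for tight closure.
\end{prop}

\begin{proof}
By Theorem \ref{known} (2) we may assume that $S$ is a domain. Fix a test
element $c$, and run two searches side by side. The first looks for $q$ with
$cf^q\notin I^{[q]}$. The second runs through finite presentations of
$S$--algebras $S'$ which include a monic equation over $S$ for each generator,
and tests whether $S\to S'$ is injective and $f\in IS'$. By
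Theorem \ref{known} (1) and (3), exactly one of the searches succeeds.
\end{proof}

To reach systems of parameters in one fixed ring, we must bound the number of
generators in Theorem \ref{main}. We use a construction in the style of the
three--generated ideals of Burch \cite{Bu} and Kohn \cite{Ko}.

\begin{lem}\label{seven}
Let $I=(f_0,\dots,f_n)$ be an $\fm$--primary ideal of $R$, let
$h_1,\dots,h_4\in I$ be a system of parameters, and let $f\in R$. In
$R[U_1,U_2]$ set $g=f(U_1U_2)^n$ and
$$
J=\Big(\sum_{i=0}^nf_iU_1^iU_2^{n-i},\ U_1^{n+1},\ U_2^{n+1},\
h_1,\dots,h_4\Big).
$$
Then $g\in J^*$ if and only if $f\in I^*$.
\end{lem}

\begin{proof}
Multiplying the first generator by $U_1^{n-i}U_2^i$ shows that
$f_i(U_1U_2)^n\in J$. Hence $f\in I^*$ implies $g\in J^*$. Conversely, suppose
that $c=\sum c_{ij}U_1^iU_2^j$ is nonzero, and that for $q\gg0$ we have
$$
cg^q\in J^{[q]}\subseteq\big(I^{[q]},U_1^{q(n+1)},U_2^{q(n+1)}\big).
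$$
For $q>\max(i,j)$, the coefficient of $U_1^{qn+i}U_2^{qn+j}$ gives
$c_{ij}f^q\in I^{[q]}$. So $f\in I^*$.
\end{proof}

\begin{thm}\label{sop}
For every prime $p$ there is a reduced standard graded ring $S$ over $\FF_p$,
with two components of dimensions seven and six, in which membership in the
tight closure of an ideal generated by a system of parameters is undecidable.
\end{thm}

\begin{proof}
Let $R'=R[U_1,U_2]$, with homogeneous maximal ideal $\mathfrak n$, and set
$$
S=R'[Y_1,\dots,Y_7]/\mathfrak n(Y_1,\dots,Y_7).
$$
This ring is reduced. Its minimal primes are $P=\mathfrak nS$ and
$Q=(Y_1,\dots,Y_7)$, with $S/P=\FF_p[Y_1,\dots,Y_7]$ and $S/Q=R'$.

Given a machine, take $f$ and $I$ from Theorem \ref{main}. Form $g$ and
$J=(g_1,\dots,g_7)$ as in Lemma \ref{seven}, using powers of a fixed system of
parameters for the $h_i$. The ideal $\mathfrak q=(g_1+Y_1,\dots,g_7+Y_7)$ maps
to $(Y_1,\dots,Y_7)$ in $S/P$, and to the $\mathfrak n$--primary ideal $J$ in
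$S/Q$. Its seven generators are therefore a system of parameters for $S$.

Since $g\in P$, Theorem \ref{known} (2) shows that $g\in\mathfrak q^*$ if and
only if $g\in J^*$ in $R'$. By Lemma \ref{seven} this happens precisely when
the machine does not halt.
\end{proof}

\end{document}
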